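\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\cR{\mathcal{R}}
\def\cJ{\mathcal{J}}
\def\eps{\varepsilon}
\title{Hydrostatics and a min-max current principle for asymmetric particle systems with several conservation laws and open boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider asymmetric exchange dynamics with $n$ conserved densities and product invariant measures, between two reservoirs that act by weak resampling. The bulk rates are fixed, with no added viscosity. We prove the hydrostatic limit for all $n$ and all positive reservoir densities. The bulk density is the saddle point of a single scalar current over a box of Riemann invariants. This extends the extremal current principle to a system of conservation laws, and establishes for these reservoirs the diagram with $2n+1$ phases predicted in \cite{cz,sz}. For one-site reservoirs we show that this selection rule can fail, whatever effective densities are assigned to them.
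\end{abstract}

\section{Introduction}

A lattice gas placed between two reservoirs settles in a stationary state that carries a current. The hydrostatic problem is to find the macroscopic density of this state. In a driven system the bulk cannot agree with both reservoirs, and the density it selects undergoes phase transitions. With one conserved quantity, the answer was computed for the exclusion process in \cite{dehp}. For a general flux $J$ and reservoir densities $\rho^l,\rho^r$, the extremal current principle of \cite{kr,ps} predicts the bulk density
\begin{equation}\label{ps}
{\rm argmin}_{[\rho^l,\rho^r]}J\ \mbox{ if }\rho^l<\rho^r,\qquad
{\rm argmax}_{[\rho^r,\rho^l]}J\ \mbox{ if }\rho^r<\rho^l .
\end{equation}
Bahadoran \cite{ba} proved \eqref{ps} for attractive systems with product invariant measures, and named the two-species model of \cite{ft} as a further target.

With several conserved quantities the current is a vector, and in general there is no monotone coupling. Cantini and Zahra \cite{cz} proposed to replace \eqref{ps} by the solution of the Riemann problem at the origin. Sch\"utz and Zahra \cite{sz} applied this rule to the $n$-species exchange process, which contains the bulk dynamics of \cite{ft}, and found $2n+1$ phases. The rule itself is heuristic. Exact diagrams are available for special models, such as those that project onto the exclusion process (\cite{ar}). Even without boundaries, the hydrodynamic limit of \cite{tv} stops at the first shock, and that of \cite{ft} requires a stirring rate that diverges with the size of the system.

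We prove the hydrostatic limit for the $n$-species exchange process at fixed rates. There is still an extremal current principle. Let $z_1,\ldots,z_n$ be the Riemann invariants, and let $\cJ$ be the sum of the currents of the species, weighted by their drifts. The bulk density is the state that achieves
\begin{equation}\label{minmax}
\min_{(z_k:\,z_k^l>z_k^r)}\ \max_{(z_k:\,z_k^l\le z_k^r)}\cJ(z_1,\ldots,z_n),
\end{equation}
where each $z_k$ ranges between its two reservoir values. For $n=1$ this is \eqref{ps}. For every $n$ it agrees with the rule of \cite{cz,sz}.

The form of the reservoirs matters. Ours resample the sites near each end at a small rate, as was done for the exclusion process in \cite{xz}, and leave no source term in the macroscopic equation. The rate profile may be independent of the size of the system. For the one-site reservoirs of \cite{ba}, we show by an example with $n=2$ that no choice of effective densities makes the rule true. So the conjecture recalled in \cite{ba}, that a boundary acts only through an effective density, does not carry over to systems. This supports the observation in \cite{cz} that boundary densities depend on the whole system.

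The key to the proof is a minimum principle for a one-parameter family of height functions. It plays the role of Serre's entropies for Temple systems (\cite{se}). We follow the minimum of such a function by an exponential transform, as in \cite{ga}, and show that each violation of the principle uses up a definite amount of Dirichlet form. A blow-up argument, in the spirit of \cite{vas}, reduces the worst violation to a straight antishock. As in the Jensen--Varadhan theory (\cite{var}), an antishock is exponentially unlikely. We deduce this from a multi-species form of an identity of Rains \cite{ra} and Emrah, Janjigian and Sepp\"al\"ainen \cite{ejs}. Finally, the interlacing of the Riemann invariants yields a Liouville theorem for solutions defined at all times. We do not treat uniqueness for the time-dependent problem, or the law of the shock position at coexistence.

Section \ref{s2} contains the model and the results. Section \ref{s3} contains the probabilistic proofs, and Section \ref{s4} the analysis of the macroscopic problem. One-site reservoirs are treated in Appendix \ref{app}.

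\section{The framework and results}\label{s2}

\textbf{Notation.} The set of species is $E=\{0,\ldots,n\}$, and $(e_\alpha)_{\alpha\in E}$ is the canonical basis of $\R^E$. We denote by $\cR$ the simplex of probability vectors on $E$, and by $\cR^\circ$ its relative interior. For $\rho\in\cR$, $\nu_\rho$ is the product measure with marginal $\rho$. Shifts are denoted by $\tau_x$, and $\eta^{x,y}$ is the configuration $\eta$ with the contents of $x$ and $y$ exchanged.

\medskip\noindent\textbf{The model on $\Z$.} Fix drifts $f_0<\cdots<f_n$, and set $F=\sum_\alpha f_\alpha$ and $K=f_n-f_0$. Let $c\ge0$ be a local function on $E^\Z$ that vanishes when $\eta(0)=\eta(1)$ and satisfies
\begin{equation}\label{rates}
c(\eta)-c(\eta^{0,1})=f_{\eta(0)}-f_{\eta(1)} .
\end{equation}
The generator is $\mathcal Lg(\eta)=\sum_xc(\tau_x\eta)[g(\eta^{x,x+1})-g(\eta)]$. When $c$ depends only on $\eta(0)$ and $\eta(1)$, this is the process of \cite{sz}. By \eqref{rates}, every $\nu_\rho$ is invariant, and under $\nu_\rho$ the current of species $\alpha$ is
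\[
J_\alpha(\rho)=\rho_\alpha(f_\alpha-u),\qquad u=u(\rho):=\sum_\alpha f_\alpha\rho_\alpha .
\]
The Euler system is $\partial_t\rho+\partial_xJ(\rho)=0$. For the drifts $(-1,0,1)$ it is the Leroux system of \cite{ft}. We set $\cJ=\sum_\alpha f_\alpha J_\alpha$.

We recall the Riemann invariants (see \cite{sz}). With $P(z)=\prod_\alpha(z-f_\alpha)$, write
\[
\ell_z(\rho):=\sum_\alpha\frac{\rho_\alpha}{z-f_\alpha}=\frac{1}{P(z)}\prod_{k=1}^n(z-z_k).
\]
The map $\rho\mapsto(z_1,\ldots,z_n)$ is a homeomorphism from $\cR$ onto $\prod_k[f_{k-1},f_k]$, and it maps $\cR^\circ$ onto the interior. For $z\in(f_{k-1},f_k)$, $\ell_z(\rho)$ has the sign of $z_k-z$. We have
\begin{equation}\label{flux}
1+\sum_\alpha\frac{J_\alpha(\rho)}{z-f_\alpha}=(z-u)\ell_z(\rho),
\end{equation}
and expansion at $z=\infty$ gives
\begin{equation}\label{uJ}
u=F-\sum_kz_k,\qquad 2\cJ=\sum_\alpha f_\alpha^2-\sum_kz_k^2-u^2 .
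\end{equation}
The characteristic speeds are $\lambda_k=z_k-u$.

\medskip\noindent\textbf{Open-boundary dynamics.} Fix $\rho^l,\rho^r\in\cR^\circ$, with invariants $z_k^l,z_k^r$. On $\{1,\ldots,N\}$, exchanges occur as above, the rates being computed after extending $\eta$ by $0$. In addition, site $x$ is resampled from $\rho^l$ at rate $\gamma_N(x)$, and from $\rho^r$ at rate $\gamma_N(N+1-x)$. We assume that $\gamma_N\ge0$ is nonincreasing on $\{1,\ldots,N\}$, and that for some integers $1\le r_N\le M_N=o(N)$,
\begin{equation}\label{res}
\gamma_N(r_N)\to0,\qquad\sum_{x>r_N}\gamma_N(x)\to\infty,\qquad\sum_{x>M_N}\gamma_N(x)\to0 .
\end{equation}

\noindent\emph{Examples.} One may take $\gamma_N(x)=1/((x+1)\log(x+1))$, which does not depend on $N$, with $r_N\sim\log N$ and $M_N\sim N/\log N$. One may also take $\gamma_N=\eps_N\mathbf 1_{[1,M_N]}$, with $\eps_N\to0$ and $\eps_NM_N\to\infty$.

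\subsection{Hydrodynamic limit points}

The microscopic height $h(t,x)\in\R^E$ satisfies $h(t,x)-h(t,x-1)=e_{\eta_t(x)}$. An exchange on $\{x,x+1\}$ changes only $h(t,x)$. A resampling leaves $h(t,\lfloor N/2\rfloor)$ unchanged. These rules define $h$ up to an additive constant.

A \emph{macroscopic height} is a Lipschitz function $h(t,x)$ such that $\rho:=\partial_xh\in\cR$ a.e.\ and $\sum_\alpha h_\alpha-x$ is constant. For either kind of height, and for $z\in\mathcal Z:=\bigcup_k(f_{k-1},f_k)$, set
\[
Y_z(t,x)=\sum_\alpha\frac{h_\alpha(t,x)}{z-f_\alpha}-t .
\]
We call $Y=\pm Y_z$ a \emph{potential}, and $\ell=\pm\ell_z$ (with the same sign) its \emph{slope function}.

A macroscopic height on a time interval times $[0,1]$ is an \emph{entropy solution} if, for every potential and all $s<t$,
\begin{equation}\label{ent}
Y(t,x)\ge\min\{Y(s,y):\ y\in[0,1],\ |y-x|\le K(t-s)\}
\end{equation}
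holds in each of the following cases:
\begin{itemize}
\item[(B)] $0<x-K(t-s)$ and $x+K(t-s)<1$;
\item[(L)] $\ell(\rho^l)<0$ and $x+K(t-s)<1$;
\item[(R)] $\ell(\rho^r)>0$ and $0<x-K(t-s)$.
\end{itemize}
Case (B) implies $\partial_th=-J(\partial_xh)$ by Lemma \ref{weak}, so that $\rho$ is a weak solution of the Euler system. Cases (L) and (R) are the boundary conditions.

\begin{theorem}\label{hydro}
Start the open system from arbitrary distributions. Let $t_N=0$ or $t_N/N\to\infty$, and set
\[
H^N(t,x)=N^{-1}\left[h(t_N+Nt,\lfloor Nx\rfloor)-h(t_N,\lfloor N/2\rfloor)\right].
\]
Every subsequence of $(H^N)$ has a further subsequence that converges in law, locally uniformly, to a random entropy solution. Its time interval is $[0,\infty)$ in the first case and $\R$ in the second.
\end{theorem}

\subsection{Hydrostatic limit and stationary entropy solutions}

Let $\mathcal I$ be the box of states for which each $z_k$ lies between $z_k^l$ and $z_k^r$. We say that a state is \emph{selected} if, for every $k$,
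\begin{equation}\label{sel}
z_k\ne z_k^l\ \Rightarrow\ u\ge z_k\vee z_k^l,\qquad
z_k\ne z_k^r\ \Rightarrow\ u\le z_k\wedge z_k^r .
\end{equation}
Let $\rho^{(k)}$ be the state with invariants $(z_1^r,\ldots,z_k^r,z_{k+1}^l,\ldots,z_n^l)$, and set
\[
C_k=F-\sum_{j<k}z_j^r-\sum_{j>k}z_j^l .
\]
There is \emph{coexistence} if $z_k^l>z_k^r$ and $z_k^l+z_k^r=C_k$ for some $k$.

\begin{proposition}\label{saddle}
(i) The selected states are exactly the saddle points of \eqref{minmax} in $\mathcal I$.

(ii) Outside coexistence there is exactly one selected state $\rho^*$. Let $k$ be the least index with $u(\rho^{(k)})\le f_k$. Then $z_j^*=z_j^r$ for $j<k$, and $z_j^*=z_j^l$ for $j>k$. Among the points between $z_k^l$ and $z_k^r$, $z_k^*$ is the closest to $C_k/2$ if $z_k^l\le z_k^r$, and the farthest otherwise.

(iii) At coexistence the selected states are $\rho^{(k-1)}$ and $\rho^{(k)}$, and they have the same flux $J$.
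\end{proposition}

\begin{theorem}\label{liouville}
Let $h$ be an entropy solution on $\R\times[0,1]$. Outside coexistence, $\rho=\rho^*$ a.e. At coexistence there is $x_0\in[0,1]$ such that, a.e.,
\begin{equation}\label{shock}
\rho(t,x)=\rho^{(k-1)}\mathbf 1_{\{x<x_0\}}+\rho^{(k)}\mathbf 1_{\{x>x_0\}} .
\end{equation}
\end{theorem}

Our main result is the following. Parts (i) and (ii) apply in particular to invariant measures.

\begin{theorem}\label{main}
Start the open system from arbitrary distributions, let $t_N/N\to\infty$, and set $\pi_N=N^{-1}\sum_ye_{\eta_{t_N}(y)}\delta_{y/N}$.

(i) Outside coexistence, $\pi_N\to\rho^*dx$ in probability.

(ii) At coexistence, every limit in law of $\pi_N$ has a density of the form \eqref{shock}.

(iii) Let $\mu_N$ be invariant measures. The mean currents through the middle bond converge to the value of $J$ at a selected state. Outside coexistence, $N^{-1}\sum_x\mu_N(\tau_xg)\to\nu_{\rho^*}(g)$ for every local function $g$.
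\end{theorem}

\noindent\textbf{Remark.} In the Riemann solution of \cite{sz}, the $k$-th wave joins $\rho^{(k-1)}$ to $\rho^{(k)}$ and solves a scalar equation with flux $z_k^2-C_kz_k$. Take $k$ as in Proposition \ref{saddle}(ii). The least speed in wave $k+1$ is $z_{k+1}^l\wedge z_{k+1}^r-u(\rho^{(k)})>0$, and likewise the speeds in wave $k-1$ are negative. Hence $\rho^*$ is the Riemann solution at the origin. By \eqref{sel}, either $\rho^*$ is one of the $n+1$ states $\rho^{(j)}$, or one of the $n$ speeds $\lambda_j(\rho^*)$ vanishes. These are the $2n+1$ phases.

\medskip
Some condition like \eqref{res} is needed. Take the drifts $(-1,0,1)$ and $c=(f_{\eta(0)}-f_{\eta(1)})^+$. Replace resampling by the reservoirs of \cite{ba}: species $\alpha$ turns into $\alpha'$ at rate $\rho^l_{\alpha'}(f_{\alpha'}-f_\alpha)^+$ at site $1$, and at rate $\rho^r_{\alpha'}(f_\alpha-f_{\alpha'})^+$ at site $N$.

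\begin{proposition}\label{hard}
For this model there are no maps $\Phi^l,\Phi^r:\cR^\circ\to\cR^\circ$ such that, for all $\rho^l,\rho^r$, the conclusions of Theorem \ref{main} hold with the boundary data $\Phi^l(\rho^l),\Phi^r(\rho^r)$.
\end{proposition}

\section{Proofs of Theorems \ref{hydro} and \ref{main}}\label{s3}

We first prove \eqref{ent} on $\Z$, with an exponential bound on its failure (Proposition \ref{cone}). We then iterate this bound in the open system.

\begin{lemma}\label{weak}
Let $h$ be a macroscopic height with $|\partial_tY_z|\le K|\partial_xY_z|$ a.e., for every $z\in\mathcal Z$. Then $\partial_th=-J(\partial_xh)$ a.e. This applies in particular to entropy solutions.
\end{lemma}

\begin{proof}
At a.e.\ point, $-P(z)\partial_tY_z$ is a monic polynomial of degree $n+1$. Its roots have sum $F$, because $\sum_\alpha\partial_th_\alpha=0$. On $[f_0,f_n]$ its modulus is at most $K\prod_k|z-z_k|$. So it equals $(z-v)\prod_k(z-z_k)$, and $v=u$ by \eqref{uJ}. Now compare with \eqref{flux}. For an entropy solution, the hypothesis follows from (B) applied to $\pm Y_z$ at points of differentiability.
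\end{proof}

\subsection{Attainable heights}

Until Subsection \ref{open} we work on $\Z$. For real $L\ge1$, set $h^L(t,x)=L^{-1}h(Lt,\lfloor Lx\rfloor)$. A family of events indexed by $L$ is \emph{negligible} if, for some $c_0>0$ and all large $L$, its probability is at most $e^{-c_0L}$ uniformly in the initial configuration. We use two standard facts.
\begin{itemize}
\item Given $c_0$, there is $A$ such that, in the graphical construction, influence travels a distance $AL$ in time $L$ with probability at most $e^{-c_0L}$.
\item Let $i\in\{1,2\}$. For a martingale with bounded jumps and predictable bracket $O(L^i)$, a deviation $\eps L^i$ is negligible.
\end{itemize}

A macroscopic height $h$ on a compact rectangle is \emph{attainable} if, for every $\eps>0$, the event that $h^L-h$ has oscillation at most $\eps$ there is not negligible. Here the process starts at the bottom of the rectangle. A height on $\R^2$ is attainable if it is so on every rectangle. Attainability is preserved by restriction (by the Markov property), by translation, by the dilations $h\mapsto r^{-1}h(r\,\cdot)$, and by uniform limits.

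Since the rates are bounded, there is a compact set of macroscopic heights (modulo constants) such that, for every $\eps$, $h^L$ is within $\eps$ of it outside a negligible event. Hence the attainable heights on a rectangle form a compact set. By a finite covering, $h^L$ is within $\eps$ of this smaller set outside a negligible event.

Let $\nu$ be the uniform product measure. For a function $p\ge0$ and an interval $I$, set
\[
D_I(p)=\sum_{x,x+1\in I}\nu\left[\left(\sqrt{p(\eta^{x,x+1})}-\sqrt{p(\eta)}\right)^2\right].
\]
A transposition in $I$ is a product of adjacent ones that uses each bond at most twice. So if $\varpi$ is a product of $q$ transpositions in $I$, the triangle and Cauchy--Schwarz inequalities give
\begin{equation}\label{exch}
|\nu[p\,(g\circ\varpi-g)]|\le4q\|g\|_\infty\big(|I|\,\nu(p)\,D_I(p)\big)^{1/2}.
\end{equation}

\begin{lemma}\label{fk}
For every $A$ there is $C_A$ with the following property. Let $I=[-AL,AL]$, and let $(V_t)_{t\in I}$ be functions of the configuration in $I$, piecewise continuous in $t$. Assume that $\nu(V_tp)\le D_I(p)$ for every probability density $p$. Then the event $\int_IV_t(\eta_t)dt\ge C_AL$ is negligible.
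\end{lemma}

\begin{proof}
By finite propagation we may work on a torus with $O(L)$ sites, where $\nu$ is invariant. By \eqref{rates}, $c(\eta)+c(\eta^{0,1})$ is bounded away from $0$ when $\eta(0)\ne\eta(1)$. Thus $-\nu(\sqrt p\,\mathcal L\sqrt p)\ge c_1D_I(p)$ for some $c_1>0$. The Feynman--Kac bound (\cite[Appendix 1]{kl}) gives $\E_\nu\exp(c_1\int_IV_tdt)\le1$. Each configuration has $\nu$-probability $e^{-O(L)}$, so Chebyshev's inequality concludes.
\end{proof}

\subsection{Counting the violations}

For $\xi=(t,x)$ and $\tau\ne0$ of either sign, set
\[
\Delta_z(\xi,\tau)=|\tau|^{-1}\,{\rm dist}\Big(Y_z(\xi),\ \{Y_z(t-\tau,y):\,|y-x|\le K|\tau|\}\Big).
\]
Let $B(\xi,\tau)$ be the closed box of points $(s,y)$ with $s$ between $t-\tau$ and $t$, and $|y-x|\le3K|\tau|$.

\begin{lemma}\label{count}
Let $h$ be attainable on a rectangle, $z\in\mathcal Z$ and $\eps>0$. There is $C$ such that $\sum_i|\tau_i|\le C$ for every finite family of disjoint boxes $B(\xi_i,\tau_i)$ in the rectangle with $\Delta_z(\xi_i,\tau_i)>\eps$.
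\end{lemma}

\begin{proof}
\emph{Step one: a soft minimum.} Consider one box. Choose $Y=\pm Y_z$ so that $Y(\xi)$ lies below the interval in the definition of $\Delta_z$. Let $a(\alpha)=\ell(e_\alpha)$ be the increments of $Y$, and $\Lambda=\max|a|$. Use microscopic coordinates centered at $L\xi$, and set $T=L|\tau|$ and $\varsigma={\rm sign}\,\tau$.

Let $\chi$ be convex and $C^2$, with $\chi=0$ on $(-\infty,0]$ and $\chi'=2\Lambda$ beyond $\min(\eps/(4\Lambda),K/2)$. For $t$ between $-\varsigma T$ and $0$, set
\[
\varphi(t,x)=T\chi\Big(\frac{|x|-K|t|}{T}\Big),\qquad\tilde Y=Y+\varphi .
\]
Then $\varsigma\partial_t\varphi=K|\partial_x\varphi|$. With $W=\Z\cap[-2KT,2KT]$ and $\beta>0$ small, define
\[
S(t)=-\frac1\beta\log\sum_{x\in W}e^{-\beta\tilde Y(t,x)},\qquad w_x=e^{\beta S(t)-\beta\tilde Y(t,x)}\mathbf 1_W(x).
\]
The weights $w_x$ depend only on $t$ and $\eta_t$, and their sum is $1$. We have $S(0)\le Y(0,0)$ and
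\[
S(-\varsigma T)\ge\min_{|x|\le KT}Y(-\varsigma T,x)-\eps T/4-o(T).
\]
So $S(0)-S(-\varsigma T)\le-\eps T/2$ when $h^L$ is close enough to $h$.

The drift of $Y(t,x)$ is $-\tau_xj$, where $j=c(\eta)[a(\eta(0))-a(\eta(1))]\pm1$. By \eqref{flux},
\begin{equation}\label{j}
|\nu_\rho(j)|\le K|\ell(\rho)| .
\end{equation}
A jump of size $s$ of $Y(t,x)$ changes $S$ by $w_x(s+O(\beta))$. Thus $S$ has drift $\sum_xw_x(\partial_t\varphi-\tau_xj)+O(\beta)$, bounded jumps, and bracket $O(T)$. Outside a negligible event, closeness of $h^L$ to $h$ therefore implies
\begin{equation}\label{V}
\int V_t(\eta_t)\,dt\ge\frac{\eps T}4,\qquad V_t:=\sum_xw_x\big(\varsigma\,\tau_xj-K|\partial_x\varphi(t,x)|\big).
\end{equation}
The integral is over the time interval of the box.

\emph{Step two: a static bound.} Let $D=D_{[-3KT,3KT]}$. We claim that, for $\beta$ small, there is $C'$ independent of the box such that, for large $T$ and every density $p$,
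\begin{equation}\label{static}
\nu(V_tp)\le\eps/8+C'D(p).
\end{equation}
An exchange on $\{y,y+1\}$ changes $\log w_x$ by at most $C\beta(\mathbf 1_{\{x=y\}}+w_y)$. Hence
\[
\sum_xD(pw_x)\le2D(p)+C\beta^2 .
\]
Set $R=\lfloor\beta^{-3/2}\rfloor$, $\vartheta=(R(D(p)+\beta^2))^{1/2}$ and $\langle g\rangle=\sum_x\nu(pw_x\tau_xg)$. By \eqref{exch} and Cauchy--Schwarz, $q$ transpositions in $(-R,R]$ change $\langle g\rangle$ by at most $Cq\|g\|_\infty\vartheta$.

Let $A_-$ and $A_+$ be the averages of $a(\eta(y))$ over $(-R,0]$ and $(0,R]$. Move the finitely many sites on which $j$ depends to distinct uniformly chosen sites of $(-R,R]$. This replaces $j$ by $\nu_\rho(j)+O(1/R)$, where $\rho$ is the empirical density of that interval. So \eqref{j} gives
\[
|\langle j\rangle|\le\tfrac K2\langle|A_++A_-|\rangle+C(R^{-1}+\vartheta).
\]
Likewise, the numbers $\langle a(\eta(y))a(\eta(y'))\rangle$ for $y\ne y'$ in $(-R,R]$ agree up to $C\vartheta$. Expanding the square,
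\[
\langle(A_+-A_-)^2\rangle\le C(R^{-1}+\vartheta).
\]
Next, $\tilde Y$ increases outwards near the ends of $W$. Since $s^+\le e^s$, for every configuration
\[
\beta\sum_xw_x\big(\tilde Y(x)-\tilde Y(x\pm R)\big)^+\le\sum_xw_{x\pm R}\le1 .
\]
Also $\tilde Y(x\pm R)-\tilde Y(x)=\pm R(\tau_xA_\pm+\partial_x\varphi)+o(1)$ as $T\to\infty$. We combine these bounds with the inequality
\[
\Big|\frac{A_++A_-}2+s\Big|\le\frac{|A_+-A_-|}2+(A_++s)^-+(A_-+s)^+,
\]
taken at $s=\partial_x\varphi$. The result is
\[
\nu(V_tp)\le C\big[(\beta R)^{-1}+(R^{-1}+\vartheta)^{1/2}+\vartheta\big]+o(1).
\]
Both $(\beta R)^{-1}$ and $R\beta^2$ are of order $\beta^{1/2}$, so Young's inequality gives \eqref{static}.

\emph{Step three.} At each time, add the functions $(V_t-\eps/8)/C'$ of the boxes present at that time. The boxes are disjoint, so the sum satisfies the hypothesis of Lemma \ref{fk}. By \eqref{V}, its time integral is at least $\eps L\sum_i|\tau_i|/(8C')$ on an event that is not negligible. Hence $\sum_i|\tau_i|\le8C'C_A/\eps$.
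\end{proof}

\begin{corollary}\label{attweak}
An attainable height satisfies $\partial_th=-J(\partial_xh)$ a.e.
\end{corollary}

\begin{proof}
Otherwise, by Lemma \ref{weak}, there are $z$, $\eps$ and a set of points $\xi$ of positive measure such that $\Delta_z(\xi,\tau)>\eps$ for $0<\tau<\eps$. For small $\tau$, a maximal disjoint family of such boxes $B(\xi,\tau)$ has of order $\tau^{-2}$ members. This contradicts Lemma \ref{count}.
\end{proof}

A \emph{shock} is a macroscopic height on $\R^2$ with constant slope $\rho^-$ on $\{x<\sigma t\}$ and constant slope $\rho^+$ on $\{x>\sigma t\}$. We allow $\rho^-=\rho^+$. Normalize it by $h(t,\sigma t)=-mt$, and set $v_\pm=u(\rho^\pm)+\sigma$. If the shock is attainable, Corollary \ref{attweak} gives the Rankine--Hugoniot relations
\begin{equation}\label{rh}
m_\alpha=\rho^-_\alpha(f_\alpha-v_-)=\rho^+_\alpha(f_\alpha-v_+).
\end{equation}

\begin{lemma}\label{blow}
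Let $h$ be attainable on $\R^2$, with $h(t,\sigma t)=-mt$. Then some locally uniform limit of functions $r^{-1}[h(\xi+r\,\cdot)-h(\xi)]$, with $\xi$ on the line $x=\sigma t$, is a shock.
\end{lemma}

\begin{proof}
\emph{Step one: removing violations off the line.} Fix $z$, $\eps$ and a box $B(\xi,\tau)$ that avoids the line. Let $\Sigma_r$ be the set of $s\in[0,1]$ with $\Delta_z((s,\sigma s)+r\xi,r\tau)>\eps$. We claim that $|\Sigma_r|\to0$ as $r\to0$.

If $|\Sigma_r|$ is bounded below along a sequence, each of these $r$ gives of order $1/r$ disjoint boxes of height $r|\tau|$. Their points are at distance of order $r$ from the line, so the families are mutually disjoint along a sparse subsequence. This contradicts Lemma \ref{count}.

A diagonal argument over countably many $(z,\eps,\xi,\tau)$ now gives a limit for which $\Delta_z(\xi,\tau)=0$ whenever $B(\xi,\tau)$ avoids the line. We replace $h$ by this limit.

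\emph{Step two: level curves.} By Arzel\`a--Ascoli applied to polygonal paths, every point off the line lies on a $K$-Lipschitz curve $x=X(t)$ along which $Y_z$ is constant. In each time direction, the curve continues forever or until it meets the line. On the line,
\begin{equation}\label{G}
Y_z(t,\sigma t)=-G(z)t,\qquad G(z):=1+\sum_\alpha\frac{m_\alpha}{z-f_\alpha}.
\end{equation}
Fix $z$ with $G(z)\ne0$, which excludes finitely many values. A level curve then meets the line at most once.

Work in the half-plane $x\ge\sigma t$. Let $T_+$ (resp.\ $T_-$) be the set of $s$ such that a level curve from $(s,\sigma s)$ is defined for all later (resp.\ earlier) times. The curve through $(s,\sigma s+1/i)$ is infinite in at least one direction. Letting $i\to\infty$ shows that $T_+\cup T_-=\R$. If $s\in T_+$, $s'\in T_-$ and $s<s'$, the two curves would meet while carrying different values. So there is $s_0\in[-\infty,\infty]$ with $(s_0,\infty)\subset T_+$ and $(-\infty,s_0)\subset T_-$.

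Let $s>s'>s_0$. The region between the line and the forward curve from $(s',\sigma s')$ is a one-sided neighborhood of $(s,\sigma s)$. From a point $(t,x)$ of this region, follow a level curve backwards, switching to the bounding curve if it is met. This path reaches the line at time $-Y_z(t,x)/G(z)$. Curves with different values do not meet, so this time is nonincreasing in $x$. Thus $\ell_z(\rho)$ does not change sign in the region. The same holds for $s<s_0$, and in the other half-plane.

\emph{Step three: traces.} Let $z$ run through a countable dense set, and choose $s$ different from all the corresponding values $s_0$. Recall that $\ell_z(\rho)$ has the sign of $z_k-z$. It follows that each $z_k$ has an essential limit at $(s,\sigma s)$ from each side. Dilation around this point gives a shock.
\end{proof}

\subsection{Local equilibrium and antishocks}

For $0\le\psi\in C_c^1(\R^2)$ with integral $1$, set
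\[
\Pi^L(g)=L^{-2}\int\sum_x\psi(t/L,x/L)\,g(\tau_x\eta_t)\,dt .
\]

\begin{lemma}\label{loceq}
Let $\rho\in\cR$, $\eps>0$, and let $g$ be local. There is $\delta>0$ for which the following event is negligible: $h^L-\rho x+J(\rho)t$ has oscillation at most $\delta$ on the support of $\psi$, and $|\Pi^L(g)-\nu_\rho(g)|>\eps$.
\end{lemma}

\begin{proof}
Let $b$ be the antisymmetric bilinear form with $b(e_\alpha,e_{\alpha'})=1/(f_\alpha-f_{\alpha'})$ for $\alpha\ne\alpha'$. Set $\omega=2c(\eta)\,b(e_{\eta(0)},e_{\eta(1)})$. For every $\rho'\in\cR$, symmetrization gives
\[
\nu_{\rho'}(\omega)=2b(J(\rho'),\rho')=1-|\rho'|^2,
\]
where $|\cdot|$ is the Euclidean norm. We claim that, outside a negligible event, the oscillation bound implies:
\begin{itemize}
\item[(a)] $\Pi^L(g'\circ\varpi-g')=O(L^{-1/2})$, for any given local $g'$ and adjacent transposition $\varpi$;
\item[(b)] $\Pi^L(e_{\eta(0)})=\rho+O(\delta)$;
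\item[(c)] $\Pi^L(\omega)=1-|\rho|^2+O(\delta)$.
\end{itemize}
A probability measure satisfying (a) exactly, for all $g'$ and $\varpi$, is a mixture of the $\nu_{\rho'}$ by de Finetti's theorem. If it also satisfies (b) and (c) exactly, then $\rho'$ has mean $\rho$ and variance zero. So the lemma follows from the claim by compactness.

For (a), let $V_t=L^{-1/2}\sum_x\psi\,\tau_x(g'\circ\varpi-g')$. By \eqref{exch}, $|\nu(V_tp)|\le C(1+D_I(p))$ for an interval $I$ of length $O(L)$. Apply Lemma \ref{fk} to $\pm V_t/C-1$. The oscillation bound is not used here. Statement (b) is a summation by parts.

For (c) we use a div-curl computation (compare \cite{var}). Write $J=J(\rho)$. Let $\hat h=h-\rho x+Jt$, normalized so that $|\hat h|\le\delta L$ on the support of $\psi(\cdot/L)$, and consider
\[
Z(t)=\sum_x\psi(t/L,x/L)\,b\big(\hat h(t,x),e_{\eta_t(x)}\big).
\]
Between jumps, $Z'=\sum_x\psi\,b(J,e_{\eta(x)})+O(\delta L)$. By (b), this integrates to $L^2(b(J,\rho)+O(\delta))$. An exchange $(\alpha,\alpha')\to(\alpha',\alpha)$ on $\{x,x+1\}$ changes $h(t,x)$ by $e_{\alpha'}-e_\alpha$, and changes $Z$ by
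\[
-\psi\,[\,2b(e_\alpha,e_{\alpha'})+b(\rho,e_\alpha-e_{\alpha'})\,]+O(\delta).
\]
There are $O(L^2)$ such exchanges. Integration by parts in time shows that the sum of $\psi\,(e_\alpha-e_{\alpha'})$ over them is $L^2(J+O(\delta))$. The total change of $Z$ is zero. Hence the sum of $2\psi\,b(e_\alpha,e_{\alpha'})$ is $L^2(2b(J,\rho)+O(\delta))$. The compensator of this sum is $L^2\Pi^L(\omega)$, which proves (c).
\end{proof}

\begin{lemma}\label{anti}
For an attainable shock,
\[
\kappa:=v_--v_++\sum_{\alpha:\,m_\alpha\ne0}m_\alpha\log\frac{\rho^+_\alpha}{\rho^-_\alpha}\le0 .
\]
\end{lemma}

\begin{proof}
\emph{Step one: an identity.} Let $\tilde\rho^\pm\in\cR^\circ$, $\theta_\alpha=\log(\tilde\rho^+_\alpha/\tilde\rho^-_\alpha)$ and $d=u(\tilde\rho^+)-u(\tilde\rho^-)$. Let $\tilde\nu$ be the product measure with marginal $\tilde\rho^-$ on $x\le0$ and $\tilde\rho^+$ on $x\ge1$. Then
\begin{equation}\label{ejs}
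\E_{\tilde\nu}\exp\big(\theta\cdot[h(0,0)-h(t,x)]\big)=e^{td}.
\end{equation}
Indeed, let $\mathcal L^\theta$ be $\mathcal L$ with the term $g(\eta^{0,1})$ multiplied by $e^{\theta_{\eta(0)}-\theta_{\eta(1)}}$. This factor equals $\tilde\nu(\eta^{0,1})/\tilde\nu(\eta)$. For local $g$ and large $R$, a change of variables and \eqref{rates} give
\[
\tilde\nu(\mathcal L^\theta g)=\tilde\nu\big[g\,(f_{\eta(R)}-f_{\eta(-R)})\big]=d\,\tilde\nu(g).
\]
Since $\mathcal L^\theta-\mathcal L$ is bounded, local functions are a core for $\mathcal L^\theta$. Hence
\[
\E_{\tilde\nu}\big[e^{\theta\cdot[h(0,0)-h(t,0)]}g(\eta_t)\big]=e^{td}\,\tilde\nu(g).
\]
Take $g(\eta_t)=e^{\theta\cdot[h(t,0)-h(t,x)]}$, for which $\tilde\nu(g)=1$. This proves \eqref{ejs}.

\emph{Step two: the shock needs rare configurations.} Suppose $\kappa>0$. Take $\tilde\rho^\pm=(1-\eps)\rho^\pm+\eps\sum_\alpha e_\alpha/(n+1)$. For small $\eps$ we have $\theta\cdot m-d\ge3\kappa/4$. By \eqref{ejs}, the event
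\[
\mathcal A=\big\{\theta\cdot[h(0,0)-h(L,\lfloor\sigma L\rfloor)]\ge L(\theta\cdot m-\kappa/4)\big\}
\]
has probability at most $e^{-\kappa L/2}$ under $\tilde\nu$.

Choose $A$, independent of $\eps$, so that the initial data outside $I=[-AL,AL]$ change the probability of $\mathcal A$ by at most $e^{-\kappa L}$. Let $\mathcal B$ be the set of configurations in $I$ having an extension from which $\mathcal A$ has probability at least $e^{-\kappa L/4}$. Then $\tilde\nu(\mathcal B)\le2e^{-\kappa L/4}$.

Set $\zeta_t=\tau_{\lfloor\sigma t\rfloor}\eta_t$. Assume that $h^L$ is close enough to the shock on a large rectangle. Then the translate of $\mathcal A$ by $(t,\lfloor\sigma t\rfloor)$ occurs for every $t\in[0,L]$. By the Markov property, the expected measure of the set of $t\in[0,L]$ at which it occurs with $\zeta_t\notin\mathcal B$ is at most $Le^{-\kappa L/4}$. So, outside a negligible event, $\zeta_t\in\mathcal B$ during at least three quarters of $[0,L]$.

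\emph{Step three: these configurations cannot persist.} For an integer $k$ and $1\le i\le k$, cut $I$ into blocks after site $0$ and after the sites congruent to $i$ modulo $k$. The content of a block is the number of particles of each species in it. Let $\mathcal E_i$ be the set of configurations whose list of block contents has $\tilde\nu$-probability at least $e^{-\kappa L/8}$.

Under $\nu_{\tilde\rho^\pm}$, a block of $k$ sites has a given empirical density $\hat\rho$ with probability at least $e^{-kg^\pm}$, where
\[
g^\pm=H(\hat\rho\,|\,\tilde\rho^\pm)+(n+1)k^{-1}\log(k+1)
\]
and $H$ is relative entropy. The functions $g^\pm$ are local and nonnegative. Their means $\nu_{\rho^\pm}(g^\pm)$ are arbitrarily small if $\eps$ is small and then $k$ is large. Apply Lemma \ref{loceq} on each side of the shock, average over $i$, and use Markov's inequality in time. We find that, outside a negligible event, $\zeta_t\in\mathcal E:=\bigcup_i\mathcal E_i$ during at least three quarters of $[0,L]$.

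Given the block contents, both $\nu$ and $\tilde\nu$ are uniform. On $\mathcal E_i$, this conditional law gives $\mathcal B$ probability at most $2e^{-\kappa L/8}$. It is a product over blocks, so it satisfies a logarithmic Sobolev inequality with a constant depending only on $k$ and $n$. The entropy inequality then yields, for every density $p$,
\[
\nu(p\,\mathbf 1_{\mathcal B\cap\mathcal E})\le C(1+D_I(p))/L .
\]
Apply Lemma \ref{fk} to $C^{-1}L\,\mathbf 1_{\mathcal B\cap\mathcal E}(\zeta_t)-1$. Outside a negligible event, $\zeta_t$ spends a time $O(1)$ in $\mathcal B\cap\mathcal E$. But closeness to the shock forces a time at least $L/2$. So the shock is not attainable.
\end{proof}

\subsection{The minimum principle on $\Z$}

\begin{proposition}\label{cone}
For every potential $Y$ and every $\eps>0$, the event
\[
Y(L,0)<\min_{|y|\le KL}Y(0,y)-\eps L
\]
is negligible.
\end{proposition}

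\begin{proof}
Let $\delta$ be the maximum of $\min_{|y|\le K}Y(0,y)-Y(1,0)$ over attainable heights on $[0,1]\times[-K,K]$. It suffices to show that $\delta\le0$. Suppose $\delta>0$. Take a maximizer, and add a constant to $Y$ so that $Y(1,0)=-\delta$.

By restriction and dilation, in the triangle $|x|\le K(1-t)$ we have
\[
Y(t,x)\ge\min_{|y-x|\le K\tau}Y(t-\tau,y)-\delta\tau,\qquad0<\tau\le t .
\]
So $Y+\delta t\ge0$ in the triangle, and each zero at time $t$ is within $K\tau$ of a zero at time $t-\tau$. Starting from the apex, we obtain a $K$-Lipschitz curve $X$ in the triangle on which $Y+\delta t=0$.

Blow up at a time in $(0,1)$ where $X$ and $h(t,X(t))$ are differentiable, and apply Lemma \ref{blow}. We get an attainable shock with $Y(t,\sigma t)=-\delta t$. By \eqref{rh} and \eqref{G},
\begin{equation}\label{Gs}
G(y)=(y-v_\pm)\ell_y(\rho^\pm),\qquad\delta=(z-v_\pm)\ell(\rho^\pm).
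\end{equation}
The inequality $Y+\delta t\ge0$ gives $\ell(\rho^-)\le0$, unless the blow-up point is on the left edge of the triangle. It gives $\ell(\rho^+)\ge0$, unless the point is on the right edge. On the right edge $\sigma=-K$, so $z-v_-\ge0$ and \eqref{Gs} gives $\delta\le0$. The left edge is excluded in the same way. Therefore
\[
\ell(\rho^-)<0<\ell(\rho^+),\qquad v_+<z<v_- .
\]
By \eqref{rh}, $\rho_\alpha^\pm=0$ if $f_\alpha\in(v_+,v_-)$, and $m_\alpha=0$ if $f_\alpha\in[v_+,v_-]$. So $y\mapsto\ell_y(\rho^\pm)$ is decreasing on $(v_+,v_-)$.

If $Y=-Y_z$, then for $v_+<y<z$,
\[
(y-v_+)\ell_z(\rho^+)\le G(y)\le(z-v_-)\ell_z(\rho^-)=-\delta .
\]
This is impossible as $y\downarrow v_+$. If $Y=Y_z$, the two expressions for $G$ in \eqref{Gs} show that $G>0$ on $(v_+,z]$ and on $[z,v_-)$. Then \eqref{G} and \eqref{rh} give $\kappa=\int_{v_+}^{v_-}G(y)dy>0$, contrary to Lemma \ref{anti}.
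\end{proof}

\subsection{The open system}\label{open}

We write $r,M,\gamma$ for $r_N,M_N,\gamma_N$. By \eqref{res}, $M-r\to\infty$.

\begin{lemma}\label{step}
Fix a potential $Y$ and $\eps>0$. There are $\beta>0$ and $L$, independent of $N$, with the following property. For large $N$ and any initial configuration, $\Theta_i(x):=\E\,e^{-\beta Y(iL,x)}$ satisfies
\[
\Theta_{i+1}(x)\le e^{2\beta\eps L}\max_{|y-x|\le KL}\Theta_i(y),\qquad M\le x\le N-M .
\]
If $\ell(\rho^l)<0$, it also satisfies
\[
\Theta_{i+1}(x)\le e^{2\beta\eps L}\max_{r\le y\le M+KL}\Theta_i(y),\qquad r\le x\le M .
\]
\end{lemma}

\begin{proof}
We estimate one step from a fixed configuration. We choose $\beta$ small, then $L$ large, and $o(1)$ refers to $N\to\infty$. Let $Y_*=\min\{Y(0,y):\,y\ge r,\ |y-x|\le KL\}$. Write $Y(L,x)=U+U'$, where $U'$ is the change caused by resamplings from $\rho^l$ in $(x,M]$. For $x\ge M$, $U'=0$. The other resamplings that affect $Y(\cdot,x)$ have total rate $o(1)$.

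Since the rates are bounded, $\E e^{-4\beta U}\le e^{C\beta L-4\beta Y_*}$ for all the $x$ considered. Now let $A$ be a large constant and $x\ge r+AL$. With probability $1-o(1)$, no site within $AL$ of $x$ is resampled before time $L$. By Proposition \ref{cone} and finite propagation, the event $U<Y_*-\eps L$ has probability at most $e^{-c_0L}$, where $c_0>0$ does not depend on $L$ or $\beta$. On this event we use Cauchy--Schwarz. For $\beta\le c_0/C$ we get
\begin{equation}\label{U}
\E e^{-2\beta U}\le2e^{2\beta\eps L-2\beta Y_*}.
\end{equation}

Next let $r\le x<M$ and $\ell(\rho^l)=-\kappa_0<0$. Set $\hat\gamma=\gamma\mathbf 1_{[1,M]}$, $a(\alpha)=\ell(e_\alpha)$, and
\[
\Gamma=\sum_{y>x}\hat\gamma(y),\qquad\Xi_t=\sum_{y>x}\hat\gamma(y)\,a(\eta_t(y)).
\]
Resampling $y\in(x,M]$ changes $Y(t,x)$ by a bounded amount of mean $a(\eta_t(y))+\kappa_0$. The exponential martingale of $-4\beta U'$ and Cauchy--Schwarz give
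\[
\big(\E e^{-2\beta U'}\big)^2\le\E\exp\Big(-4\beta\int_0^L(\Xi_t+\kappa_0\Gamma)dt+C\beta^2\Gamma L\Big).
\]
Because $\hat\gamma$ is monotone, the variation of $\Xi$ on $[0,L]$ is dominated by a compound Poisson variable with jumps $O(\gamma(r))$ and mean $O(L\gamma(r)(1+\Gamma))$. As $\gamma(r)\to0$, for small $\beta$ we obtain
\begin{equation}\label{Up}
\E e^{-2\beta U'}\le\exp\big(-2\beta L\,\Xi_0-\beta\kappa_0\Gamma L+o(1)\big).
\end{equation}
Summation by parts gives
\[
L\,\Xi_0=\sum_{x<y\le M}q_y[Y(0,y)-Y(0,x)],\qquad q_y=L[\hat\gamma(y)-\hat\gamma(y+1)]\ge0 .
\]
Here $\sum_yq_y=o(1)$, and $Y(0,x)-Y_*=O(L)$. So, up to $o(1)$, $Y_*+L\,\Xi_0$ is a convex combination of $Y_*$ and the values $Y(0,y)$. By \eqref{U}, \eqref{Up}, Cauchy--Schwarz and convexity,
\begin{equation}\label{one}
\E e^{-\beta Y(L,x)}\le2e^{\beta\eps L}\Big[e^{-\beta Y_*}+\sum_{x<y\le M}q_ye^{-\beta Y(0,y)}\Big].
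\end{equation}
For $x\ge M$, \eqref{one} follows from \eqref{U} alone. For $r\le x<r+AL$, we use the crude bound on $U$ in place of \eqref{U}. There $\Gamma\to\infty$ by \eqref{res}, so the term $\beta\kappa_0\Gamma L$ in \eqref{Up} absorbs the loss and \eqref{one} still holds.

Finally, bound $e^{-\beta Y_*}$ by a sum of at most $2KL+1$ terms $e^{-\beta Y(0,y)}$. Take $L$ with $4(KL+1)\le e^{\beta\eps L}$, and use the Markov property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hydro}]
On $[M,N-M]$ the height makes bounded jumps at a bounded rate. Elsewhere it is within $O(M)=o(N)$ of its value at $M$ or $N-M$. So $(H^N)$ is tight, and its limits are macroscopic heights.

Fix $z$, a sign, and $(s,t,x)$ as in case (B) or (L). Condition on the configuration at time $t_N+Ns$, and iterate Lemma \ref{step} about $N(t-s)/L$ times. By Chebyshev's inequality, \eqref{ent} holds for $H^N$ up to an error $3\eps(t-s)+o(1)$, with probability tending to $1$. Case (R) is symmetric. So a limit satisfies \eqref{ent} almost surely for a countable dense set of parameters, and for all of them by continuity.
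\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorems \ref{hydro} and \ref{liouville} give (i) and (ii). They also give the convergence of the currents, because the variables $H^N(1,1/2)$ are uniformly integrable.

For local equilibrium, take $\psi$ supported in $(0,1)^2$. Let $\mu$ be a limit of the measures $g\mapsto\E_{\mu_N}\Pi^N(g)$. It is shift-invariant and invariant for $\mathcal L$. Statement (a) in the proof of Lemma \ref{loceq}, applied to the process started from $\mu$, shows that $\mu$ is exchangeable. The proofs of (b) and (c) apply to the open system with $L=N$ and $\rho=\rho^*$. Indeed only $o(N)$ resamplings affect them, and each contributes $O(N)$ to sums of order $N^2$. Hence $\mu=\nu_{\rho^*}$. Since $\psi$ is arbitrary, (iii) follows.
\end{proof}

\section{Proofs of Proposition \ref{saddle} and Theorem \ref{liouville}}\label{s4}

Both results rest on the following consequence of interlacing. For a compact set $\mathcal S$ of states, upper and lower bars denote maxima and minima over $\mathcal S$.

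\begin{lemma}\label{inter}
Let $\mathcal S\subset\mathcal I$ be compact, with more than one point. Assume that, for every $k$,
\begin{equation}\label{selS}
z_k\not\equiv z_k^l\ \Rightarrow\ \overline u\ge\overline z_k\vee z_k^l,\qquad
z_k\not\equiv z_k^r\ \Rightarrow\ \underline u\le\underline z_k\wedge z_k^r .
\end{equation}
Then exactly one invariant $z_k$ is nonconstant on $\mathcal S$. Moreover $z_j\equiv z_j^r$ for $j<k$, $z_j\equiv z_j^l$ for $j>k$, and
\[
\overline u=\overline z_k\ge z_k^l,\qquad\underline u=\underline z_k\le z_k^r,\qquad\overline z_k+\underline z_k=C_k .
\]
\end{lemma}

\begin{proof}
Let $i\le k$ be the least and the greatest indices of nonconstant invariants. By \eqref{selS} and \eqref{uJ},
\[
\overline z_k-\underline z_i\le\overline u-\underline u\le\sum_{j=i}^k(\overline z_j-\underline z_j).
\]
The intervals $[\underline z_j,\overline z_j]\subset(f_{j-1},f_j)$ are disjoint, so $i=k$. Equality then forces $\overline u=\overline z_k$ and $\underline u=\underline z_k$. In particular $u$ takes its values in $(f_{k-1},f_k)$, and \eqref{selS} identifies the other invariants. Finally $u=C_k-z_k$.
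\end{proof}

\begin{proof}[Proof of Proposition \ref{saddle}]
Condition \eqref{sel} implies that the state is in $\mathcal I$. When only $z_k$ varies, $C=u+z_k$ is fixed and $\cJ={\rm const}-(z_k-C/2)^2$. Hence \eqref{sel} for the index $k$ says exactly that $z_k$ maximizes $\cJ$ on its interval if $z_k^l\le z_k^r$, and minimizes it otherwise. In particular, saddle points are selected.

Consider the state described in (ii), with either choice in case of a tie. It satisfies \eqref{sel} for the index $k$. If $z_k^*=z_k^r$, then $u=u(\rho^{(k)})\le f_k$, and otherwise $u\le z_k^*<f_k$. In the same way $u>f_{k-1}$. This gives \eqref{sel} for the other indices, so the state is selected.

Two distinct selected states form a set to which Lemma \ref{inter} applies. At the one with $z_k=\overline z_k$ we have $u=\underline z_k<z_k$, so $\overline z_k=z_k^l$ by \eqref{sel}. Likewise $\underline z_k=z_k^r$. Thus there is coexistence, the two states are $\rho^{(k-1)}$ and $\rho^{(k)}$, and $k$ is determined by $u\in(f_{k-1},f_k)$. Conversely, at coexistence these two states satisfy \eqref{sel}. They differ by the exchange of $z_k$ and $u$, so they have the same flux by \eqref{flux}. This proves (ii) and (iii).

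Finally, let $\rho^*$ be selected. Since $\cJ$ is smooth and concave in $(z_k)$, $\rho^*$ maximizes it jointly in the coordinates with $z_k^l\le z_k^r$. Freeze these coordinates, and let $\rho'$ minimize $\cJ$ in the others. Both $\rho^*$ and $\rho'$ are selected for the data obtained by setting $z_k^l=z_k^r=z_k^*$ in the frozen coordinates. By (ii) and (iii), $\cJ(\rho')=\cJ(\rho^*)$. So $\rho^*$ is a saddle point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Let $\mathcal S$ be the essential range of $\rho$.

\emph{Step one: $\mathcal S\subset\mathcal I$.} Let $Y$ be a potential with $\ell(\rho^l)<0$ and $\ell(\rho^r)<0$. Suppose that $Y(t,y)<Y(t,y')$ for some $y<y'$. Apply (L) to $Y$ at $y$, and (R) to $-Y$ at $y'$. For small $\tau$ we get $y_1<y_1'$ with
\[
Y(t-\tau,y_1)\le Y(t,y)<Y(t,y')\le Y(t-\tau,y_1').
\]
Since $Y$ is Lipschitz, the two points stay a fixed distance apart, and the step can be repeated with the same $\tau$. So $Y(t,0)$ is bounded as $t\to-\infty$.

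If $\mathcal S\not\subset\mathcal I$, this applies to $Y_z$ or $-Y_z$ for all $z$ in some interval. Let $v$ be a limit point of $h(t,0)/t$ as $t\to-\infty$. Then $\sum_\alpha v_\alpha/(z-f_\alpha)=1$ on that interval. This is impossible for a rational function that vanishes at infinity.

\emph{Step two: $\mathcal S$ satisfies \eqref{selS}.} Let $z\in\mathcal Z$ with $v:=z-\overline u>0$, and let $Y=\pm Y_z$ with $\ell(\rho^l)<0$. We claim that $\ell(\rho)\le0$ a.e. Consider the Lipschitz function
\[
\Psi(t,x)=\max_{0\le y\le y'\le x}[Y(t,y')-Y(t,y)]\ge0 .
\]
Take an interior point where $\Psi>0$, where $\Psi$ and $h$ are differentiable, and where $\partial_tY=-(z-u)\partial_xY$ with $u\le\overline u$. Let $y<y'$ be optimal. By (L), $Y(t-\tau,\cdot)\le Y(t,y)$ somewhere in $[0,y+K\tau]$.

If $y'<x$, then by (B), $Y(t-\tau,\cdot)\ge Y(t,y')$ somewhere within $K\tau$ of $y'$. If $y'=x$, then $\partial_xY\ge0$, and
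\[
Y(t-\tau,x-v\tau)=Y(t,x)+\tau(\overline u-u)\partial_xY+o(\tau)\ge Y(t,x)+o(\tau).
\]
In both cases $\Psi(t-\tau,x-v\tau)\ge\Psi(t,x)+o(\tau)$. Hence $\partial_t\Psi+v\partial_x\Psi\le0$ a.e. Since $\Psi(t,0)=0$ and $v>0$, we get $\Psi\equiv0$, which is the claim.

So no $z>\overline u$ lies strictly between $z_k^l$ and a value taken by $z_k$ on $\mathcal S$. This is the first half of \eqref{selS}. The second half follows in the same way from (R).

\emph{Step three: one nonconstant invariant.} If $\mathcal S$ is a single point, that point is selected and we are done. Otherwise Lemma \ref{inter} applies. Let $z_0=C_k/2$. For $z\in(f_{k-1},f_k)$ we have $\ell_z(\rho)=b_z(z_k-z)$ with a constant $b_z>0$. The function $W=Y_{z_0}/b_{z_0}$ satisfies
\[
\partial_xW=z_k-z_0,\qquad\partial_tW=-(\partial_xW)^2,
\]
\[
Y_z/b_z=W-(z-z_0)x+(z-z_0)^2t+{\rm const}.
\]

Suppose $z_k^l\le z_k^r$. Then $z_k^l<z_0<z_k^r$, and by (L) and (R) the minimum $\min_xW(t,x)$ is nondecreasing in $t$. But $W$ is nonincreasing in $t$. So the minimum is constant, $W$ is bounded, and $\iint(\partial_xW)^2<\infty$. Along some sequence $t_i\to-\infty$, $W(t_i,\cdot)$ therefore converges uniformly to this minimum. By monotonicity $W$ is constant, so $z_k$ is constant. This is a contradiction.

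Hence $z_k^l>z_k^r$. By Lemma \ref{inter} and step one, $z_k^l=z_0+d$ and $z_k^r=z_0-d$ for some $d>0$. So there is coexistence, and $|\partial_xW|\le d$. The function $\tilde W=W+d^2t$ is nondecreasing in $t$.

For $|z-z_0|<d$, (L) and (R) applied to $-Y_z$ show that $\max_xY_z(t,x)$ is nonincreasing. Letting $z\to z_0\pm d$, we find that $\tilde W(t,0)$ and $\tilde W(t,1)$ are nonincreasing, hence constant. So $\tilde W(t,\cdot)$ decreases to a limit $\tilde W_\infty$ as $t\to-\infty$.

A limit of time translates of $h$ is again an entropy solution. Therefore $|\tilde W_\infty'|=d$ a.e.\ by Lemma \ref{weak}, and $\tilde W_\infty$ has no interior local minimum by (B). So $\tilde W_\infty$ has slope $d$ up to some $x_0$ and slope $-d$ afterwards. It is the largest $d$-Lipschitz function with its boundary values. Since $\tilde W\ge\tilde W_\infty$, the two are equal, and this is \eqref{shock}.
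\end{proof}

\appendix
\section{One-site reservoirs}\label{app}

\begin{proof}[Proof of Proposition \ref{hard}]
Label the species $-,0,+$, and consider
\begin{align*}
\rho'&=(0.475,\ 0.45,\ 0.075),&(z_1,z_2,u)&=(-0.5,\ 0.9,\ -0.4),\\
\rho''&=(0.095,\ 0.81,\ 0.095),&(z_1,z_2,u)&=(-0.9,\ 0.9,\ 0).
\end{align*}
Suppose that $\Phi^l$ and $\Phi^r$ exist. When $\rho^l=\rho^r=\rho$, the measure $\nu_\rho$ is invariant, because the open generator is $\mathcal L$ averaged over the outside sites (as in \cite{ba}). So $\rho$ is selected for the data $\Phi^l(\rho),\Phi^r(\rho)$.

For $\rho=\rho'$ we have $u<z_2$, so \eqref{sel} gives $z_2(\Phi^l(\rho'))=0.9$. It follows that $\rho''$ satisfies the first half of \eqref{sel} for the left datum $\Phi^l(\rho')$: the second invariants agree, and $u(\rho'')=0=f_1$. It satisfies the second half for the right datum $\Phi^r(\rho'')$, by the previous paragraph. So for $\rho^l=\rho'$ and $\rho^r=\rho''$, the stationary currents $j_\pm$ of the species $\pm$ converge to $J_\pm(\rho'')=\pm0.095$.

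Let $p$ be the stationary law of $\eta(1)$. The stationary currents are the same through every bond and through the left boundary. Hence
\[
j_-=-(\rho'_0+2\rho'_+)\,p_-=-0.6\,p_-,\qquad j_+=\rho'_+(p_0+2p_-)\le0.075\,(1+p_-).
\]
In the limit this gives $0.095\le0.075\,(1+0.095/0.6)<0.087$, a contradiction.
\end{proof}

\end{document}
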